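\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Ff}{\mathfrak{F}}
\newcommand{\Mf}{\mathfrak{M}}
\newcommand{\gf}{\mathfrak{g}}
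\newcommand{\df}{\mathfrak{d}}
\newcommand{\Att}{\mathcal{A}tt}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dive}{div}

\title{Attainable sets of the bilinear Dirac equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for every time $T$ and every initial state, the $L^2$-closure of the attainable set of the Dirac equation $\rmi\psi'=(H+u(t)W)\psi$ on $\R^2$ or $\R^3$. The drift $H$ has continuous spectrum and may describe a hydrogen atom, $W$ is a single bounded electrostatic potential, and $u$ is a real control.

For $W$ analytic and nondegenerate, the balance laws of the vector and axial currents are the only constraints if and only if $W$ has no Euclidean symmetry. One scalar control then achieves, in the same time, every transfer that an arbitrary electromagnetic field can achieve. In the plane, the closure is the ball of radius $T$ for the $\infty$-Wasserstein distance $d_\infty$ between position densities. In space, it is described by a convex feasibility problem, and the minimal time between two states lies between $d_\infty$ and $(d_\infty^2+\pi^2/4m^2)^{1/2}$, where $m>0$ is the mass. Both bounds are attained.
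\end{abstract}

\tableofcontents

\section{Introduction}

A relativistic particle of spin $1/2$, driven by an electrostatic field of fixed shape and variable intensity, obeys the bilinear control system
\begin{equation}\label{eq:main}
\rmi\,\partial_t\psi=\bigl(H+u(t)W(x)\bigr)\psi,\qquad H=-\rmi\,\alpha\cdot\nabla+m\beta+V(x),
\end{equation}
in $\Hc=L^2(\R^d,S)$. Here $m\geq0$ and $\hbar=c=1$. Denoting the Pauli matrices by $\sigma=(\sigma_1,\sigma_2,\sigma_3)$, we consider two cases:
\begin{itemize}
\item $d=2$, $S=\C^2$, $\alpha=(\sigma_1,\sigma_2)$, $\beta=\sigma_3$, and $I=\{+\}$;
\item $d=3$, $S=\C^2\oplus\C^2$, $\alpha_j=\sigma_j\oplus(-\sigma_j)$, $\beta$ exchanges the two summands, and $I=\{+,-\}$.
\end{itemize}
The set $I$ labels the summands $\C^2$ of $S$, called chiralities. We write $\Pi_\iota$, $\iota\in I$, for the corresponding projections and $\psi_\iota=\Pi_\iota\psi$. Throughout the paper the potentials satisfy the following.

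\begin{assumption}\label{ass:ass}
$V$ is real, locally bounded outside a finite set, and $(-\rmi\alpha\cdot\nabla)$-bounded with relative bound less than $1$. $W$ is real, bounded and real analytic on $\R^d$.
\end{assumption}

The operators $H+uW$, $u\in\R$, are then self-adjoint on $H^1(\R^d,S)$. A piecewise constant control taking the values $u_1,\dots,u_p\in\R$ during successive times $\tau_1,\dots,\tau_p$, with sum $T$, defines the propagator
\[
\Upsilon^u_T=e^{-\rmi\tau_p(H+u_pW)}\circ\cdots\circ e^{-\rmi\tau_1(H+u_1W)}.
\]
Our subject is the attainable set at time $T$,
\[
\Att_T(\psi_0)=\{\Upsilon^u_T\psi_0\mid u\text{ piecewise constant on }[0,T]\}.
\]
We list three obstructions to controllability and prove that, for nondegenerate $W$, a system free of the third one reaches a dense subset of what the second one allows.

\subsection{Elementary obstructions to controllability}

\subsubsection{Compactness}
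Since $W$ is bounded, the states attained from $\psi_0$ lie in a countable union of compact sets. This is due to Ball, Marsden, and Slemrod \cite{BMS} for $L^r$ controls, $r>1$, and to Boussa\"id, Caponigro, and Chambrion \cite{BCC} for $L^1$ controls. The natural object to describe is therefore the closure $\overline{\Att_T(\psi_0)}$ in $\Hc$. It is the same for piecewise constant and for $L^1$ controls.

\subsubsection{Balance of the currents}
For a function $\varrho(t,x)$ with values in the Hermitian operators on $S$, set
\begin{equation}\label{eq:E}
\Ec_\iota(\varrho)=\partial_t\Tr(\Pi_\iota\varrho)+\dive\Tr(\alpha\Pi_\iota\varrho)-\Tr(\rmi m[\beta,\Pi_\iota]\varrho),\qquad\iota\in I.
\end{equation}
Whatever the control, a solution of \eqref{eq:main} satisfies $\Ec_\iota(\psi\psi^*)=0$. For $d=2$ this is the continuity equation. For $d=3$ the sum and the difference of the two equations are the balance laws of the vector and axial currents.

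In dual form, let $\Tc$ be the space of observables $f=\sum_\iota f_\iota\Pi_\iota$, where the $f_\iota$ are smooth real functions on $[0,T]\times\R^d$, bounded with their first derivatives. Set
\[
\Lc f=\partial_tf+\alpha\cdot\nabla f+\rmi m[\beta,f].
\]
If the matrix $\Lc f$ is nonnegative everywhere, then $\langle\psi,f\psi\rangle$ is nondecreasing along every trajectory.

\subsubsection{Symmetries}
\begin{definition}
A \emph{symmetry} of $W$ is a Euclidean isometry $\varphi\neq\mathrm{id}$ of $\R^d$ such that $W\circ\varphi=\epsilon W+c$ for some $\epsilon\in\{1,-1\}$ and $c\in\R$.
\end{definition}
A symmetry ties the action of the control near $x$ to its action near $\varphi(x)$. The sign $\epsilon=-1$ comes from charge conjugation.

\subsection{Attainable sets in quantum control}

Most of the literature concerns the Schr\"odinger equation. In dimension one, exact controllability results are available in suitable spaces, see \cite{BL} and, for a recent global result with several controls, \cite{Ner}. In higher dimension one usually studies closures. When the drift has discrete spectrum, the union over all times of the attainable sets is dense under nonresonance conditions \cite{CMSB}. Transfers between bound states in the presence of continuous spectrum are obtained in \cite{Mir}.

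At a given time, the known results are of two kinds. For some systems with several controls, the closure is the whole sphere for every $T>0$, see Beauchard and Pozzoli \cite{BP} and Parada \cite{Par}. For others there is an obstruction in small time \cite{BCT,BBS}, and one only has bounds on the minimal time. Its computation is among the difficulties singled out in \cite{BCS}. Beauchard, Perrin, and Pozzoli \cite{BPP} study the minimal time of a bilinear wave equation on tori, which does not preserve the norm. Apart from explicitly solvable models, we do not know of a quantum PDE with nontrivial minimal times whose attainable sets have been determined, up to closure, at every time. Nor do we know of a global controllability result for \eqref{eq:main}.

The upper bound that we show to be sharp has been studied outside control theory. Eckstein and Miller \cite{EM} proved that Dirac position densities evolve causally in the sense of optimal transport. Observables with $\Lc f\geq0$ are essentially the causal elements of Franco and Eckstein \cite{FE}, whose analysis of two-sheeted space-times contains the proper-time condition \eqref{eq:proper} below. Its link with chirality is discussed in \cite{EFM}. Our contribution is the converse: every transfer allowed by this causal order is realized by a control.

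\subsection{Impulsive control}

Short and intense pulses produce some unitary operators in an arbitrarily small time. Following Khaneja, Brockett, and Glaser \cite{KBG}, we first identify a group of such operators and then study the motion modulo this group.

For the first step we use saturation by conjugated dynamics, as in \cite{DN,BP}, and a polynomial approximation argument from ensemble control \cite{LK}. For the Schr\"odinger equation, conjugation by a phase $f$ yields $|\nabla f|^2$ with one sign only. Here it yields $\alpha\cdot\nabla f$ with both signs, and a second conjugation leads back to a new scalar function. This is why one control is enough. For the second step we use the loops of Gromov's convex integration \cite{Gro}, with oscillations in time only.

\subsection{Main results}

\subsubsection{Description of the attainable set}

Let $D_W=\nabla W\cdot\nabla$ and, where $\nabla W\neq0$, let $\Lambda=D_W^2W/(2D_WW)$.

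\begin{definition}\label{def:nondeg}
$W$ is \emph{nondegenerate} if $\nabla W$ and $\nabla\Lambda$ are linearly independent at some point, and the gradients of $D_WW,\dots,D_W^dW$ are linearly independent at some point.
\end{definition}

This holds, for instance, if $W$ has a critical point where the eigenvalues of the Hessian are distinct and nonzero, see Section~\ref{sec:potential}.

\begin{theorem}\label{thm:main}
Let $W$ be nondegenerate and without symmetry. For every $T>0$ and all unit vectors $\psi_0,\psi_1\in\Hc$, the following are equivalent.
\begin{itemize}
\item[$(i)$] $\psi_1\in\overline{\Att_T(\psi_0)}$.
\item[$(ii)$] $\langle\psi_1,f(T)\psi_1\rangle\geq\langle\psi_0,f(0)\psi_0\rangle$ for every $f\in\Tc$ with $\Lc f\geq0$.
\item[$(iii)$] There is a finite measure $\varrho$ on $[0,T]\times\R^d$, with values in the nonnegative operators on $S$, such that for every compactly supported $f\in\Tc$
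\begin{equation}\label{eq:weak}
\langle\psi_1,f(T)\psi_1\rangle-\langle\psi_0,f(0)\psi_0\rangle=\int\Tr(\Lc f\,\mathrm{d}\varrho).
\end{equation}
\end{itemize}
\end{theorem}
\begin{proof}
See Sections~\ref{sec:monotone} and~\ref{sec:proof}.
\end{proof}

Condition $(iii)$ asks for a nonnegative solution, of any rank, of the linear system $\Ec_\iota(\varrho)=0$ that joins the densities $|\psi_{0,\iota}|^2$ to the densities $|\psi_{1,\iota}|^2$. It is a convex problem, and it involves neither $V$ nor $W$. The hypothesis on symmetries is necessary.

\begin{proposition}\label{prop:sym}
If $W$ has a symmetry, there are unit vectors $\psi_0,\psi_1$ which satisfy $(ii)$ and $(iii)$ for every $T>0$, while $(i)$ fails for small $T$.
\end{proposition}
\begin{proof}
See Section~\ref{sec:sym}.
\end{proof}

\begin{remark}
Condition $(ii)$ remains necessary when $u(t)W(x)$ is replaced by any bounded electromagnetic potential $\Phi(t,x)+\alpha\cdot A(t,x)$, because such a potential commutes with every $f\in\Tc$. Hence the single control of Theorem~\ref{thm:main} approximates every transfer produced by these potentials, with no loss of time.
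\end{remark}

\subsubsection{Minimal time}

For two finite measures $\mu,\nu$ on $\R^d$, let $d_\infty(\mu,\nu)$ be the least $r\geq 0$ such that some coupling of $\mu$ and $\nu$ is supported in $\{|x-y|\leq r\}$, and $+\infty$ if there is none. Let $T_{\min}(\psi_0,\psi_1)$ be the infimum of the times $T>0$ for which $(i)$ holds.

\begin{corollary}\label{cor:time}
Let $W$ be nondegenerate and without symmetry, let $T>0$, and let $\psi_0,\psi_1$ be unit vectors. Write $\ell=d_\infty(|\psi_0|^2,|\psi_1|^2)$.
\begin{itemize}
\item[$(a)$] If $d=2$, then $\psi_1\in\overline{\Att_T(\psi_0)}$ if and only if $\ell\leq T$.
\item[$(b)$] If $d=3$ and $m=0$, then $\psi_1\in\overline{\Att_T(\psi_0)}$ if and only if $d_\infty(|\psi_{0,\iota}|^2,|\psi_{1,\iota}|^2)\leq T$ for both chiralities.
\item[$(c)$] If $d=3$, the position densities of the elements of $\overline{\Att_T(\psi_0)}$ are exactly the probability densities $\rho$ with $d_\infty(|\psi_0|^2,\rho)\leq T$.
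\item[$(d)$] If $d=3$ and $m>0$, then
\[
\ell\leq T_{\min}(\psi_0,\psi_1)\leq\Bigl(\ell^2+\frac{\pi^2}{4m^2}\Bigr)^{1/2},
\]
and each bound is attained for some pairs of states.
\end{itemize}
If $d=2$ or $m>0$, the union over $T$ of the sets $\Att_T(\psi_0)$ is dense in the unit sphere.
\end{corollary}
\begin{proof}
See Section~\ref{sec:time}.
\end{proof}

\begin{remark}
No bound on the amplitude of the controls is claimed, and the results concern one state at a time. We do not know whether nondegeneracy can be dropped.
\end{remark}

\subsection{Contents}

Section~\ref{sec:upper} contains the upper bounds. In Section~\ref{sec:fast} we show that all local spin rotations are attained in zero time. In Section~\ref{sec:real} we turn solutions of the balance laws into trajectories, which completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:examples} is devoted to minimal times and examples. The appendices gather the classical results we use and two technical lemmas.

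\section{Upper bounds for the attainable set}\label{sec:upper}

\subsection{Monotone observables}\label{sec:monotone}

\begin{proof}[Proof of $(i)\Rightarrow(ii)$]
Let $\psi(t)=\Upsilon^u_t\psi_0$ and $f\in\Tc$. If $\psi_0\in H^1$, then $\psi$ is continuous in $H^1$ and piecewise $C^1$ in $\Hc$. Since $\rmi[H+uW,f]=\alpha\cdot\nabla f+\rmi m[\beta,f]$,
\[
\langle\psi(T),f(T)\psi(T)\rangle-\langle\psi_0,f(0)\psi_0\rangle=\int_0^T\langle\psi(t),\Lc f(t)\psi(t)\rangle\,\mathrm{d}t.
\]
By density this holds for every $\psi_0\in\Hc$. The inequality in $(ii)$ follows for $\psi_1=\psi(T)$, and it passes to the closure.
\end{proof}

\begin{proof}[Proof of $(ii)\Rightarrow(iii)$]
Let $E$ be the real space spanned by the constant $\Id$ and the continuous Hermitian-valued functions on $[0,T]\times\R^d$ vanishing at infinity. Let $\Tc_0\subset\Tc$ be spanned by $t\,\Id$ and the compactly supported observables. Then $\Lc\Tc_0$ is a subspace of $E$ containing $\Id=\Lc(t\,\Id)$.

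By $(ii)$, the map sending $\Lc f$ to the left-hand side of \eqref{eq:weak} is a well-defined positive linear form on $\Lc\Tc_0$. Every element of $E$ is bounded above by a multiple of $\Id$. By M.~Riesz's extension theorem, the form extends to a positive, hence bounded, form on $E$. Its restriction to the functions vanishing at infinity is represented by the required measure.
\end{proof}

\subsection{Symmetric control potentials}\label{sec:sym}

\begin{proof}[Proof of Proposition~\ref{prop:sym}]
Let $W\circ\varphi=\epsilon W+c$. For a unit vector $e\in\R^d$, conjugation by $\beta(\alpha\cdot e)$ acts on $\alpha$ as the reflection across $e^\perp$. Since reflections generate $O(d)$, there is a constant unitary matrix $\Gamma$ such that $\psi\mapsto\Gamma\,\psi\circ\varphi$ commutes with $\alpha\cdot\nabla$. The antiunitary map $\psi\mapsto\beta\alpha_2\overline\psi$ also commutes with $\alpha\cdot\nabla$. Let $J$ be the first map if $\epsilon=1$, and the composition of the two if $\epsilon=-1$. For every real function $\Phi$ we have $J(\rmi\Phi)=\rmi\epsilon(\Phi\circ\varphi)J$. In particular $J(\rmi W)=\rmi(W+\epsilon c)J$.

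Choose a ball $B$ disjoint from $\varphi(B)$, on which $V$ and $V\circ\varphi$ are bounded. Let $\chi\in C_c^\infty(B)$ equal $1$ on a smaller ball $B'$. For a solution $\psi$ of \eqref{eq:main}, put $z(t)=\langle\psi(t),\chi J\psi(t)\rangle$. In $z'$, the terms containing $u$ add up to $-\rmi\epsilon cuz$, the derivatives add up to $\langle\psi,(\alpha\cdot\nabla\chi)J\psi\rangle$, and the other terms are bounded. Thus $|z|$ is Lipschitz on unit solutions, with a constant $C$ independent of $u$.

Let $h$ be a scalar function supported in $B'$ with $\|h\|^2=1/2$. Let $\xi$ and $\xi'$ be the products of $h$ by the two basis vectors of the first summand of $S$. Set
\[
\psi_0=\xi+J^{-1}\xi,\qquad\psi_1=\xi'+J^{-1}\xi.
\]
These unit vectors have the same densities $\rho_\iota=|\psi_{0,\iota}|^2$. Hence $\varrho=\frac12\sum_\iota\rho_\iota\Pi_\iota\,\mathrm{d}t\,\mathrm{d}x$ satisfies \eqref{eq:weak} for every $T$ and every $f\in\Tc$, which gives $(ii)$ and $(iii)$. On the other hand $\chi J\psi_0=\chi J\psi_1=\xi$, so $z$ equals $1/2$ at $\psi_0$ and $0$ at $\psi_1$. Therefore $(i)$ fails when $CT<1/2$.
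\end{proof}

\section{Propagators attained in zero time}\label{sec:fast}

\subsection{Definitions and notations}

Let $\Sc_T$ be the set of unitary operators that are strong limits of propagators $\Upsilon^u_T$. Let $\Gc$ be the set of unitary strong limits of sequences $U_n\in\Sc_{T_n}$ with $T_n\to0$. On unitary operators the strong topology is metrizable and the product is continuous. Hence $\Sc_T\Sc_{T'}\subset\Sc_{T+T'}$, and $\Gc$ is closed and stable under products. Moreover
\begin{equation}\label{eq:absorb}
\Gc\,\Sc_T\,\Gc\subset\Sc_T\qquad(T>0).
\end{equation}
Indeed, if $G=\lim\Upsilon^{v_n}_{T_n}$ with $T_n\to0$, then $G\Upsilon^u_T=\lim\Upsilon^{v_n}_{T_n}\Upsilon^u_{T-T_n}$, and likewise in the other order.

A \emph{matrix potential} is a measurable function $B$ on $\R^d$ with values in the Hermitian operators on $S$ that commute with the $\Pi_\iota$. Real functions are regarded as matrix potentials. Define
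\[
\Ff=\{B\mid e^{\rmi sB}\in\Gc\text{ for every }s\in\R\}.
\]

\begin{lemma}\label{lem:F}
$\Ff$ is a real vector space containing $W$. It is stable under almost everywhere limits and under $(B,B')\mapsto\rmi[B,B']$.
\end{lemma}
\begin{proof}
The propagators $e^{-\rmi\tau H+\rmi sW}$ tend strongly to $e^{\rmi sW}$ as $\tau\to0$, because the generators converge on the core $H^1$. Almost everywhere convergence of unitary matrices implies strong convergence of the multiplication operators. The other assertions follow from this fact and from the Lie product and commutator formulas, applied at each point.
\end{proof}

\subsection{Two generating rules}

\begin{lemma}\label{lem:average}
Let $\Omega\subset\R^d$ be open and of full measure, and let $Z$ be a matrix potential, locally bounded on $\Omega$. Consider finite sums
\[
A_n=\sum_l\theta_{n,l}\,e^{-\rmi B_{n,l}}He^{\rmi B_{n,l}},\qquad\theta_{n,l}>0,
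\]
where the $B_{n,l}\in\Ff$ are smooth on $\Omega$. Assume that $\Theta_n=\sum_l\theta_{n,l}\to0$ and that $A_n\xi\to Z\xi$ for every $\xi\in C_c^\infty(\Omega,S)$. Then $e^{-\rmi tZ}\in\Gc$ for every $t\geq0$.
\end{lemma}
\begin{proof}
By \eqref{eq:absorb}, the product $F_n(\delta)=\prod_le^{-\rmi B_{n,l}}e^{-\rmi\delta\theta_{n,l}H}e^{\rmi B_{n,l}}$ belongs to $\Sc_{\delta\Theta_n}$. For $\xi\in C_c^\infty(\Omega,S)$ we have $\delta^{-1}(F_n(\delta)-1)\xi\to-\rmi A_n\xi$ as $\delta\to0$.

Some countable subset of $C_c^\infty(\Omega,S)$ spans a core of $Z$. By a diagonal choice there are $\delta_n\to0$ such that $\delta_n^{-1}(F_n(\delta_n)-1)\to-\rmi Z$ on this core. By the Trotter--Chernoff theorem, $F_n(\delta_n)^{\lfloor t/\delta_n\rfloor}\to e^{-\rmi tZ}$ strongly. The duration of this product is at most $t\Theta_n$, which tends to $0$.
\end{proof}

Let $\Mf$ be the field of quotients of real analytic functions on $\R^d$. A nonzero element of $\Mf$ is analytic and nonzero on an open set of full measure. For a vector field $X\in\Mf^d$ we write $Xh=X\cdot\nabla h$, and we set
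\[
L(X)=\frac{X(|X|^2)}{2|X|^2}\in\Mf\quad\text{if }X\neq0,\qquad L(0)=0.
\]
Note that $L(\nabla W)=\Lambda$ and
\begin{equation}\label{eq:Leibniz}
L(hX)=Xh+hL(X)\qquad(h\in\Mf).
\end{equation}

\begin{lemma}\label{lem:rules}
Let $f\in\Mf$ and $X\in\Mf^d$.
\begin{itemize}
\item[$(a)$] If $f\in\Ff$, then $\alpha\cdot\nabla f\in\Ff$.
\item[$(b)$] If $\alpha\cdot X\in\Ff$, then $L(X)\in\Ff$.
\end{itemize}
\end{lemma}
\begin{proof}
For $(a)$, apply Lemma~\ref{lem:average} to
\[
\tfrac1n\,e^{\mp\rmi nf}He^{\pm\rmi nf}=\tfrac1nH\pm\alpha\cdot\nabla f.
\]

For $(b)$, let $X\neq0$ and let $\Omega$ be an open set of full measure where $X$ is analytic and nonzero. Put $a=|X|$ and $\nu=\alpha\cdot X/a$, so that $\nu^2=1$. The matrix $G_s=e^{\rmi s\alpha\cdot X}=\cos(sa)+\rmi\nu\sin(sa)$ satisfies
\[
-\rmi\partial_jG_s=s(\partial_ja)\nu G_s+\sin(sa)\partial_j\nu.
\]
Splitting $\nabla a$ into its components parallel and orthogonal to $X$, we get $(\alpha\cdot\nabla a)\nu=L(X)+N$, where $N$ anticommutes with $\nu$. Hence, for $\xi\in C_c^\infty(\Omega,S)$,
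\[
G_s^*HG_s\xi=s\bigl(L(X)+e^{-2\rmi sa\nu}N\bigr)\xi+O(1)
\]
in $\Hc$, uniformly in $s$. Take $s_l=\pm(n+l/\sqrt n)$ for $1\leq l\leq n$, with a common sign, and
\[
A_n=\frac1n\sum_{l=1}^n\frac1{|s_l|}G_{s_l}^*HG_{s_l}.
\]
Summing a geometric series shows that $\frac1n\sum_le^{-2\rmi s_la\nu}=O(n^{-1/2})$ on the support of $\xi$. Thus $A_n\xi\to\pm L(X)\xi$, and Lemma~\ref{lem:average} applies since $\Theta_n\leq1/n$.
\end{proof}

\subsection{Local spin rotations}

To a measurable map $b:\R^d\times I\to\R^3$ we associate the matrix potential $\bigoplus_\iota\sigma\cdot b(x,\iota)$.

\begin{proposition}\label{prop:gauge}
If $W$ is nondegenerate and has no symmetry, all these matrix potentials belong to $\Ff$.
\end{proposition}

\begin{proof}
Let $\gf$ be the set of maps $b$ whose matrix potential is in $\Ff$. By Lemma~\ref{lem:F}, it is a vector space stable under cross products and almost everywhere limits. For $X\in\Mf^d$, the potential $\alpha\cdot X$ corresponds to $\widetilde X(x,\iota)=\iota X(x)$, with $\R^2\subset\R^3$ if $d=2$. Let
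\[
\Vc=\{X\in\Mf^d\mid\widetilde X\in\gf\}.
\]
By Lemma~\ref{lem:rules}, $\Vc$ contains $\nabla W$, and it contains $\nabla L(X)$ whenever it contains $X$. In particular $\nabla\Lambda\in\Vc$.

By nondegeneracy and analyticity, $\nabla W$ and $\nabla\Lambda$ are independent almost everywhere. So Lemma~\ref{lem:Lie} in Appendix~\ref{app:Lie} applies. It provides an algebra $\Rc$ of functions on $\R^d\times I$, made of all functions measurable for some $\sigma$-algebra, such that $\Rc\gf\subset\gf$ and $b\cdot b'\in\Rc$ for $b,b'\in\gf$. It remains to show that $\Rc$ contains every measurable function.

Let $K=\Mf\cap\Rc$, where elements of $\Mf$ are viewed as independent of $\iota$. Then $K$ is a field, $\Vc$ is a vector space over $K$, and $X\cdot Y\in K$ for $X,Y\in\Vc$.

\medskip\noindent\emph{Step 1: products of derivatives.} Let $X,Y\in\Vc$. By \eqref{eq:Leibniz}, the differential operator
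\[
Ph=Y\cdot\nabla L(hX)=Y\bigl(Xh+hL(X)\bigr)
\]
maps $K$ into $K$. Expanding $P(hk)-hPk-kPh+hkP1$, we find
\begin{equation}\label{eq:carre}
(Xh)(Yk)+(Xk)(Yh)\in K\qquad(h,k\in K).
\end{equation}

\medskip\noindent\emph{Step 2: $K$ contains local coordinates.} The functions $h_1=|\nabla W|^2$ and $h_3=\nabla W\cdot\nabla\Lambda$ are in $K$. Since $D_Wh_1=2h_1\Lambda$, \eqref{eq:carre} shows that $h_2=\Lambda^2$ is in $K$ too. We have
\[
D_WW=h_1,\qquad D_W^2W=2h_1\Lambda,\qquad D_W^3W=4h_1\Lambda^2+2h_1h_3.
\]
By nondegeneracy, $\Phi=(h_1,\dots,h_d)$ is therefore an analytic local diffeomorphism on an open set $\Omega$ of full measure. We may assume that $\nabla W\neq0$ on $\Omega$.

\medskip\noindent\emph{Step 3: $K$ contains the metric.} Fix $x_0\in\Omega$ and let $h\in K$ be a quadratic form in $\Phi-\Phi(x_0)$. The field $\nabla(D_Wh+h\Lambda)$ belongs to $\Vc$, and its value at $x_0$ is $\nabla^2h(x_0)\nabla W(x_0)$. This can be any vector. Hence $\Vc$ contains fields $X_1,\dots,X_d$ that are independent almost everywhere. The inverse $(\gamma^{ij})$ of their Gram matrix has entries in $K$. By \eqref{eq:carre}, $|\nabla h|^2=\sum\gamma^{ij}(X_ih)(X_jh)\in K$ for all $h\in K$. By polarization,
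\begin{equation}\label{eq:metric}
\nabla h\cdot\nabla k\in K\qquad(h,k\in K).
\end{equation}

\medskip\noindent\emph{Step 4: $K$ has no local symmetry.} Let $\varphi$ be an analytic local diffeomorphism from a connected open set $O\subset\Omega$ into $\Omega$, with $h\circ\varphi=h$ for all $h\in K$. We claim that $\varphi=\mathrm{id}$.

Fix $x\in O$, and put $A=D\varphi(x)$ and $v_i=\nabla h_i(\varphi(x))$ for $i\leq d$. The $v_i$ form a basis and $\nabla h_i(x)=A^{\mathsf T}v_i$. By \eqref{eq:metric}, $\varphi$ preserves the functions $\nabla h_i\cdot\nabla h_j$, so $A$ is orthogonal. Thus $\varphi$ is the restriction of a Euclidean isometry.

By \eqref{eq:carre}, $\varphi$ also preserves $(D_Wh_i)(D_Wh_j)$. This gives $A\nabla W(x)=\pm\nabla W(\varphi(x))$, with a constant sign on $O$. Hence $W\circ\varphi\mp W$ is constant on $O$, and on $\R^d$ by analyticity. Since $W$ has no symmetry, $\varphi=\mathrm{id}$.

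\medskip\noindent\emph{Step 5: $K$ separates points.} Cover $\Omega$ by countably many balls $U_i\subset\Omega$ on which $\Phi$ is injective. Consider the map $\varphi=(\Phi|_{U_j})^{-1}\circ\Phi$ on a connected component $O$ of $U_i\cap\Phi^{-1}(\Phi(U_j))$. If $\varphi\neq\mathrm{id}$, Step 4 gives $h_O\in K$ with $h_O\circ\varphi\not\equiv h_O$. By analyticity, $h_O\circ\varphi\neq h_O$ almost everywhere on $O$.

There are countably many such components. Two distinct points of $\Omega$ with the same image under $\Phi$ are of the form $x,\varphi(x)$ for one of them. So $\Phi$ and the $h_O$ together define an injective Borel map on a Borel set of full measure. By the Lusin--Souslin theorem, $\Rc$ contains all measurable functions of $x$.

This ends the proof if $d=2$. If $d=3$, $\Rc$ also contains
\[
\widetilde X_1\cdot(\widetilde X_2\times\widetilde X_3)=\iota\det(X_1,X_2,X_3),
\]
and therefore the function $\iota$.
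\end{proof}

For $\psi,\psi'\in\Hc$, define
\[
\df(\psi,\psi')=\Bigl(\sum_\iota\bigl\|\,|\psi_\iota|-|\psi'_\iota|\,\bigr\|_{L^2}^2\Bigr)^{1/2}.
\]
This pseudo-distance is bounded by $\|\psi-\psi'\|$.

\begin{corollary}\label{cor:gauge}
Under the hypotheses of Proposition~\ref{prop:gauge}, for all $\psi,\psi'\in\Hc$ there is $G\in\Gc$ with $\|G\psi-\psi'\|=\df(\psi,\psi')$.
\end{corollary}
\begin{proof}
The group $SU(2)$ acts simply transitively on the unit sphere of $\C^2$. At each point, and for each $\iota$, take the element sending the direction of $\psi_\iota(x)$ to that of $\psi'_\iota(x)$, or the identity if one of them vanishes. This measurable map has a measurable logarithm, and Proposition~\ref{prop:gauge} applies.
\end{proof}

\section{From balance laws to trajectories}\label{sec:real}

By Corollary~\ref{cor:gauge}, the direction of each $\psi_\iota(x)$ can be reset at no cost, and only the moduli have to follow the equation. Their evolution is governed by the rank-one matrix $\psi\psi^*$. We shall make the directions oscillate quickly in time, so that the average of $\psi\psi^*$ is the given $\varrho$. In this section $\rho_\iota=\Tr(\Pi_\iota\varrho)$.

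\subsection{Regularization}

\begin{lemma}\label{lem:reg}
Assume $(iii)$ and let $\eta>0$. There are a positive function $g$ on $\R^d$ with $\sqrt g\in H^1$, and a smooth solution $\varrho$ of $\Ec_\iota(\varrho)=0$, $\iota\in I$, on $[0,T]\times\R^d$, such that
\begin{equation}\label{eq:bounds}
\varrho\geq cg\,\Id,\qquad|\partial_{t,x}^\gamma\varrho|\leq C_\gamma g\quad\text{for every multi-index }\gamma,
\end{equation}
with $c>0$, and
\[
\sum_\iota\bigl\|\rho_\iota(0)-|\psi_{0,\iota}|^2\bigr\|_{L^1}\leq\eta,\qquad
\sum_\iota\bigl\|\rho_\iota(T)-|\psi_{1,\iota}|^2\bigr\|_{L^1}\leq\eta.
\]
\end{lemma}
\begin{proof}
Start from the measure $\varrho$ in $(iii)$. It is finite, so a cutoff argument extends \eqref{eq:weak} to all $f\in\Tc$. Taking $f=\chi(t)\Id$ shows that the time marginal of $\Tr\varrho$ is the Lebesgue measure. Hence $\varrho=\varrho_t\,\mathrm{d}t$, where $\Tr\varrho_t$ is a probability measure. Extend $\varrho_t$ by $\frac12\sum_\iota|\psi_{0,\iota}|^2\Pi_\iota$ for $t<0$, and by $\frac12\sum_\iota|\psi_{1,\iota}|^2\Pi_\iota$ for $t>T$. The extension solves $\Ec_\iota(\varrho)=0$ on $\R\times\R^d$ in the sense of distributions.

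Let $k$ be the probability density proportional to $\exp(-\sqrt{1+|x|^2})$, so that $|\partial^\gamma k|\leq C_\gamma k$. Put $k_\delta=\delta^{-d}k(\cdot/\delta)$, $\varrho^\delta_t=\varrho_t*k_\delta$ and $g=|\psi_0|^2*k_\delta$. Then $|\nabla g|\leq Cg$, so $\sqrt g\in H^1$. The equations have constant coefficients, so $\varrho^\delta$ is a solution. By positivity, $|\partial_x^\gamma\varrho^\delta|\leq C_{\gamma,\delta}\Tr\varrho^\delta$, and the equations give
\[
|\partial_t\rho_\iota^\delta|\leq C_\delta\Tr\varrho^\delta.
\]
Thus the $\rho^\delta_\iota$ are Lipschitz in $t$, and Gronwall's lemma yields $\Tr\varrho^\delta\leq C'_\delta\,g$ for $t\in[-1,T+1]$.

Finally, convolve $\varrho^\delta$ in time with a nonnegative mollifier of width $\delta'<1$, and add the stationary solution $\delta'g\,\Id$. The result satisfies \eqref{eq:bounds}. Its densities at $t=0$ and $t=T$ differ from $|\psi_{0,\iota}|^2*k_\delta$ and $|\psi_{1,\iota}|^2*k_\delta$ by at most $C''_\delta\delta'g$. It suffices to choose $\delta$, and then $\delta'$, small enough.
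\end{proof}

\subsection{Oscillating spinors}

\begin{lemma}\label{lem:osc}
Let $\varrho$ and $g$ be as in Lemma~\ref{lem:reg}. For small $\varepsilon>0$ there is a smooth $\Psi:[0,T]\times\R^d\to S$, each of whose derivatives is $O(\sqrt g)$, such that
\[
\bigl||\Psi_\iota|^2-\rho_\iota\bigr|\leq C\varepsilon g,\qquad|\Ec_\iota(\Psi\Psi^*)|\leq C\varepsilon g,
\]
where $C$ does not depend on $\varepsilon$.
\end{lemma}
\begin{proof}
Let $D=\sum_\iota\sqrt{\rho_\iota}\,\Pi_\iota$ and $M=D^{-1}\varrho D^{-1}$. By \eqref{eq:bounds}, $M$ has bounded derivatives and takes its values in a compact set of positive definite matrices with $\Tr(\Pi_\iota M)=1$. Lemma~\ref{lem:loop} in Appendix~\ref{app:loops} gives a smooth function $\zeta(\theta,M)$, $1$-periodic in $\theta$, with $|\zeta_\iota|=1$ and $\int_0^1\zeta\zeta^*\mathrm{d}\theta=M$. Set
\[
\Xi(\theta,t,x)=D(t,x)\,\zeta(\theta,M(t,x)).
\]
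Then $|\Xi_\iota|^2=\rho_\iota$ and $\int_0^1\Xi\Xi^*\mathrm{d}\theta=\varrho$.

Let $q_\iota(\theta,t,x)$ be $\Ec_\iota(\Xi\Xi^*)$, computed for fixed $\theta$. Its mean in $\theta$ is $\Ec_\iota(\varrho)=0$. Hence $r_\iota=-\int_0^\theta q_\iota$ is periodic, and it is $O(g)$ together with its derivatives. For small $\varepsilon$ define
\[
\Psi_\iota(t,x)=\bigl(\rho_\iota(t,x)+\varepsilon r_\iota(t/\varepsilon,t,x)\bigr)^{1/2}\,\zeta_\iota\bigl(t/\varepsilon,M(t,x)\bigr).
\]
The difference between $\Psi\Psi^*$ and $\Xi\Xi^*$, evaluated at $\theta=t/\varepsilon$, is $O(\varepsilon g)$, and so are its $x$-derivatives. The only time derivative in \eqref{eq:E} is
\[
\partial_t|\Psi_\iota|^2=\partial_t\rho_\iota-q_\iota(t/\varepsilon,t,x)+O(\varepsilon g).
\]
Therefore $\Ec_\iota(\Psi\Psi^*)=q_\iota-q_\iota+O(\varepsilon g)$.
\end{proof}

\subsection{The attainable set}\label{sec:proof}

\begin{proof}[Proof of $(iii)\Rightarrow(i)$]
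Fix $\eta$, then a small $\varepsilon$, and let $\Psi$ be given by Lemmas~\ref{lem:reg} and~\ref{lem:osc}. Below, $C$ and $c$ may depend on $\eta$ but not on $\varepsilon$. We have $|\Psi_\iota|\geq c\sqrt g$ and $\Psi\in C^1([0,T],H^1)$.

The residual $R=\partial_t\Psi+\rmi H\Psi$ is continuous in $\Hc$ and satisfies
\[
|R|\leq C_\varepsilon(1+|V|)\sqrt g.
\]
The right-hand side is in $L^2$ because $\sqrt g\in H^1$. Since $V$ is real, a direct computation gives, pointwise,
\begin{equation}\label{eq:radial}
2\,\Re(\Psi_\iota^*R_\iota)=\Ec_\iota(\Psi\Psi^*)=O(\varepsilon g).
\end{equation}

Let $\tau=T/n$ and $t_k=k\tau$. As $n\to\infty$, uniformly in $k$,
\[
e^{-\rmi\tau H}\Psi(t_{k-1})=\Psi(t_k)-\tau R(t_k)+o(\tau)\quad\text{in }\Hc.
\]
For $a,b\in\C^2$ with $a\neq0$, the identity $|a-b|^2-|a|^2=|b|^2-2\Re(a^*b)$ and the triangle inequality give
\[
\bigl||a-b|-|a|\bigr|\leq\frac{2|\Re(a^*b)|}{|a|}+\min\Bigl(|b|,\frac{|b|^2}{|a|}\Bigr).
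\]
Apply this to $a=\Psi_\iota(t_k)$ and $b=\tau R_\iota(t_k)$. By \eqref{eq:radial}, the first term is at most $C\tau\varepsilon\sqrt g$. The second is at most
\[
\tau C_\varepsilon(1+|V|)\sqrt g\,\min\bigl(1,C_\varepsilon\tau(1+|V|)\bigr),
\]
whose $L^2$ norm is $o(\tau)$ by dominated convergence. Hence
\begin{equation}\label{eq:steps}
\sum_{k=1}^n\df\bigl(e^{-\rmi\tau H}\Psi(t_{k-1}),\Psi(t_k)\bigr)\leq CT\varepsilon+o(1).
\end{equation}

By Corollary~\ref{cor:gauge}, choose $G_0,\dots,G_{n+1}\in\Gc$ realizing, in this order, the distance $\df(\psi_0,\Psi(0))$, the $n$ distances in \eqref{eq:steps}, and $\df(\Psi(T),\psi_1)$. By \eqref{eq:absorb},
\[
U=G_{n+1}G_ne^{-\rmi\tau H}G_{n-1}\cdots G_1e^{-\rmi\tau H}G_0\in\Sc_T.
\]
All the factors are unitary, so $\|U\psi_0-\psi_1\|$ is at most the sum of these $n+2$ distances. Since $\|\sqrt\rho-\sqrt{\rho'}\|_{L^2}^2\leq\|\rho-\rho'\|_{L^1}$, the first and the last one are at most $\sqrt\eta+C\varepsilon$. Therefore
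\[
\mathrm{dist}\bigl(\psi_1,\Att_T(\psi_0)\bigr)\leq2\sqrt\eta+C\varepsilon+o(1).
\]
Let $n\to\infty$, then $\varepsilon\to0$, then $\eta\to0$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Minimal times}\label{sec:time}

We first build solutions of the balance laws from straight world lines. For $d=3$, let $x_0,x_1\in\R^3$ and $\vartheta_0,\vartheta_1\in[0,\pi/2]$ satisfy
\begin{equation}\label{eq:proper}
|x_1-x_0|\leq T,\qquad|\vartheta_1-\vartheta_0|\leq m\sqrt{T^2-|x_1-x_0|^2}.
\end{equation}
Let $x(t)$ and $\vartheta(t)$ be the affine interpolations on $[0,T]$, and $v=x'$. Put $z=\rmi\vartheta'\sin\vartheta\cos\vartheta/(2m)$, or $z=0$ if $m=0$, and
\[
M(t)=\begin{pmatrix}\frac12\cos^2\vartheta\,(1+\sigma\cdot v)&z\,\Id\\ \bar z\,\Id&\frac12\sin^2\vartheta\,(1-\sigma\cdot v)\end{pmatrix}.
\]
Diagonalizing $\sigma\cdot v$ shows that \eqref{eq:proper} implies $M\geq0$. For $f\in\Tc$,
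\[
\frac{\mathrm{d}}{\mathrm{d}t}\bigl[f_+(t,x(t))\cos^2\vartheta+f_-(t,x(t))\sin^2\vartheta\bigr]=\Tr\bigl(\Lc f(t,x(t))M(t)\bigr).
\]
Average $M(t)\delta_{x(t)}\mathrm{d}t$ over a probability measure $\mathbb P$ carried by the data \eqref{eq:proper}. This proves $(iii)$ whenever, for $j=0,1$, the images of $\cos^2\vartheta_j\,\mathbb P$ and $\sin^2\vartheta_j\,\mathbb P$ under $x_j$ are $|\psi_{j,+}|^2$ and $|\psi_{j,-}|^2$. For $d=2$ the same holds with $\vartheta=0$ and $M=\frac12(1+\alpha\cdot v)$.

\begin{proof}[Proof of Corollary~\ref{cor:time}]
\emph{Necessary conditions.} Let $F\subset\R^d$ be compact, and let $F_r$ denote its closed $r$-neighbourhood. Let $p$ be a smooth function with $|\nabla p|\leq1$ and $|p-\mathrm{dist}(\cdot,F)|\leq\delta$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-2\delta]$ and to $1$ on $[-\delta,\infty)$. For $f=\chi(t-p(x))\Id$ we have $\Lc f=\chi'\cdot(1-\alpha\cdot\nabla p)\geq0$. Letting $\delta\to0$ in $(ii)$ gives
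\[
\int_F|\psi_0|^2\leq\int_{F_T}|\psi_1|^2.
\]
By Strassen's theorem, $\ell\leq T$. If $m=0$, the same argument applies to $\chi(t-p)\Pi_\iota$. It shows that the mass of each chirality cannot decrease, hence is conserved, and that the conditions in $(b)$ are necessary.

\emph{Sufficient conditions.} For $(a)$, let $\mathbb P$ be an optimal coupling of the densities. For $(b)$, add optimal couplings for the two chiralities, with $\vartheta=0$ and $\vartheta=\pi/2$ respectively.

For $(c)$, take an optimal coupling of $|\psi_0|^2$ and $\rho$, and define $\vartheta_0=\vartheta_1$ by $\cos\vartheta_0=|\psi_{0,+}(x_0)|/|\psi_0(x_0)|$. The two final measures add up to $\rho$, so they are the chiral densities of some $\psi_1\in\Hc$.

For the upper bound in $(d)$, take an optimal coupling of the position densities, and define $\vartheta_j$ by $\cos\vartheta_j=|\psi_{j,+}(x_j)|/|\psi_j(x_j)|$. Since $|\vartheta_1-\vartheta_0|\leq\pi/2$, condition \eqref{eq:proper} holds for $T^2=\ell^2+\pi^2/4m^2$.

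\emph{Sharpness in $(d)$.} If $\psi_{0,-}=\psi_{1,-}=0$, the choice $\vartheta=0$ gives $T_{\min}=\ell$. Along every trajectory,
\[
\Bigl|\frac{\mathrm{d}}{\mathrm{d}t}\|\psi_-\|^2\Bigr|\leq2m\|\psi_+\|\,\|\psi_-\|,
\]
so $\arcsin\|\psi_-\|$ is $m$-Lipschitz. If $\psi_{0,-}=\psi_{1,+}=0$ and $\ell=0$, we obtain $T_{\min}=\pi/2m$.

The last assertion of the corollary holds because compactly supported states are dense, $\ell$ is finite between two of them, and the propagators are unitary.
\end{proof}

\subsection{An explicit control potential}\label{sec:potential}

Suppose that $W$ has a critical point $x_0$ whose Hessian has distinct nonzero eigenvalues $\lambda_1,\dots,\lambda_d$. In suitable orthonormal coordinates, $\delta^{-2}(W(x_0+\delta x)-W(x_0))$ tends to $W_0=\frac12\sum\lambda_jx_j^2$ in $C^\infty_{\rm loc}$ as $\delta\to0$. The conditions of Definition~\ref{def:nondeg} are open and invariant under this rescaling, so it is enough to check them for $W_0$.

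The functions $D_{W_0}^kW_0=2^{k-1}\sum\lambda_j^{k+1}x_j^2$, $1\leq k\leq d$, have independent gradients where $x_1\cdots x_d\neq0$, by Vandermonde's formula. The function $\Lambda$ is nonconstant and $x\cdot\nabla\Lambda=0$, whereas $x\cdot\nabla W_0=2W_0$. So $\nabla\Lambda$ is not everywhere parallel to $\nabla W_0$, and $W$ is nondegenerate.

For instance, let
\begin{equation}\label{eq:example}
W=e^{-Q},\qquad Q(x)=\sum_{j=1}^d\bigl(x_j^4+x_j^3+jx_j^2\bigr).
\end{equation}
The origin is a critical point of the above type. Since $W$ is positive and vanishes at infinity, a symmetry must preserve $Q$. In the variables $y_j=x_j+\frac14$,
\[
Q=\sum_j\Bigl(y_j^4+\bigl(j-\tfrac38\bigr)y_j^2+\bigl(\tfrac18-\tfrac j2\bigr)y_j\Bigr)+\text{const}.
\]
Let $y\mapsto Ay+b$ be an isometry preserving $Q$. The quartic terms force $A$ to be a signed permutation, and the cubic terms give $b=0$. The quadratic terms make $A$ diagonal, and the linear terms give $A=\Id$. Hence Theorem~\ref{thm:main} applies to \eqref{eq:example}, for every $m$ and $V$.

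\subsection{The relativistic hydrogen atom}

Let $d=3$, $m>0$ and $V=-\gamma/|x|$ with $0<\gamma<1/2$. Assumption~\ref{ass:ass} holds by Hardy's inequality. With the single decaying potential \eqref{eq:example}, the atom is approximately controllable on the whole unit sphere, scattering states included. At each time, the closure of its attainable set is the same as for a free particle.

\appendix

\section{Notations and classical results}

Scalar products are antilinear in the first variable, and $\psi\psi^*$ is the rank-one operator on $S$ defined by a spinor $\psi$. Measurable functions are identified when they agree almost everywhere, and densities are identified with measures.

\paragraph{Trotter--Chernoff theorem} \cite[Chapter~1, Theorem~6.5]{EK}. Let $F_n$ be contractions, let $\delta_n>0$ tend to $0$, and let $A$ generate a strongly continuous contraction semigroup. If $\delta_n^{-1}(F_n-1)\xi\to A\xi$ for all $\xi$ in a core of $A$, then $F_n^{\lfloor t/\delta_n\rfloor}\to e^{tA}$ strongly for every $t\geq0$.

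\paragraph{Strassen's theorem} \cite[Theorem~11]{Str}. Two finite measures $\mu,\nu$ of equal mass on $\R^d$ have a coupling supported in $\{|x-y|\leq T\}$ if and only if $\mu(F)\leq\nu(F_T)$ for every compact set $F$.

\paragraph{Lusin--Souslin theorem} \cite[Section~15.A]{Kec}. An injective Borel map between standard Borel spaces sends Borel sets to Borel sets. In particular, countably many real Borel functions that separate points generate the Borel $\sigma$-algebra.

\section{Lie algebras of vector-valued functions}\label{app:Lie}

\begin{lemma}\label{lem:Lie}
Let $\gf$ be a vector space of measurable $\R^3$-valued functions on a measure space, stable under cross products and almost everywhere limits. Assume that $b\times b'\neq0$ almost everywhere for some $b,b'\in\gf$. Then there are a measurable orthonormal frame $(e_1,e_2,e_3)$ and a sub-$\sigma$-algebra, with algebra of real measurable functions $\Rc$, such that $\gf=\Rc e_1+\Rc e_2+\Rc e_3$.
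\end{lemma}
\begin{proof}
Let $a,a'\in\gf$ be pointwise orthogonal, with $a\neq0$ almost everywhere. Since $a\times(a\times a')=-|a|^2a'$, we have $P(|a|^2)a'\in\gf$ for every polynomial $P$. Locally uniform approximation on $(0,\infty)$ gives $|a|^{\pm1}a'\in\gf$.

The maps $b$, $b_2=b\times b'$ and $b_3=b\times b_2$ are pairwise orthogonal, and $|b_3|=|b|\,|b_2|$. Hence $\gf$ contains the orthonormal frame
\[
e_1=\frac{|b_2|}{|b_3|}\,b,\qquad e_2=\frac{|b|}{|b_3|}\,b_2,\qquad e_3=e_1\times e_2.
\]
Let $\Rc=\{h\mid he_1\in\gf\}$. Taking cross products with the frame shows that $e_1$ may be replaced by $e_2$ or $e_3$ in this definition. For $a\in\gf$ and $i\neq j$ we have $e_j\times(e_i\times a)=(a\cdot e_j)e_i$. So the coordinates of $a$ are in $\Rc$, and $\gf=\sum_i\Rc e_i$.

Since $he_1\times ke_2=hke_3$, the space $\Rc$ is a unital algebra, and it is closed under almost everywhere limits. The sets whose indicator lies in $\Rc$ therefore form a $\sigma$-algebra. By polynomial approximation, it contains $\{h>t\}$ for all $h\in\Rc$ and $t\in\R$. Thus $\Rc$ is the algebra of functions measurable for it.
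\end{proof}

\section{Loops with prescribed average}\label{app:loops}

Let $\mathcal P=\{\zeta\in S\mid|\zeta_\iota|=1,\ \iota\in I\}$. Let $\mathcal A$ be the affine space of Hermitian operators $M$ on $S$ with $\Tr(\Pi_\iota M)=1$ for $\iota\in I$. The construction below is the classical one of convex integration \cite[Section~2.4]{Gro}.

\begin{lemma}\label{lem:loop}
Let $\Kc_0\subset\mathcal A$ be a compact set of positive definite matrices. There are a neighbourhood $\mathcal N$ of $\Kc_0$ in $\mathcal A$ and a smooth map $\zeta:\R/\Z\times\mathcal N\to\mathcal P$ such that $\int_0^1\zeta(\theta,M)\zeta(\theta,M)^*\,\mathrm{d}\theta=M$.
\end{lemma}
\begin{proof}
The set $\Kc=\{M\in\mathcal A\mid M\geq0\}$ is convex and compact, and $\Kc_0$ lies in its interior relative to $\mathcal A$. If $M\in\Kc$ has rank at least $2$, the Hermitian operators on its range form a space of dimension at least $4$. As there are at most two trace constraints, $M$ is not extreme. So $\Kc$ is the convex hull of the matrices $\zeta\zeta^*$, $\zeta\in\mathcal P$.

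For a sufficiently dense finite set $\zeta^1,\dots,\zeta^p$ in $\mathcal P$, the interior $\mathcal O$ of the convex hull of the $\zeta^l\zeta^{l*}$ contains $\Kc_0$. Every $M\in\mathcal O$ can be written $\sum_lw_l(M)\zeta^l\zeta^{l*}$, with smooth positive weights of sum $1$. Indeed, affine weights exist locally, and they can be glued by a partition of unity.

The manifold $\mathcal P$ is connected. Join $\zeta^l$ to $\zeta^{l+1}$, cyclically, by a smooth arc $\gamma_l:[0,1]\to\mathcal P$ that is constant near its ends. Set $M_*=\frac1p\sum_l\int_0^1\gamma_l\gamma_l^*$. For small $\delta>0$ and $M$ near $\Kc_0$, the matrix $M'=(M-\delta M_*)/(1-\delta)$ lies in $\mathcal O$.

For $l=1,\dots,p$ in turn, let the loop rest at $\zeta^l$ for a time $(1-\delta)w_l(M')$ and then run through $\gamma_l$ in time $\delta/p$. It is smooth in $(\theta,M)$, and the average of $\zeta\zeta^*$ is $(1-\delta)M'+\delta M_*=M$.
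\end{proof}

\end{document}
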